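\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\C}{\mathcal C}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\FillRad}{\operatorname{FillRad}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\CP}{\mathrm{CP}}
\newcommand{\SL}{\mathrm{SL}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Closed geodesics, volume and short loops]{Length of closed geodesics, volume and contraction of short loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the length of the shortest closed geodesic of a closed Riemannian manifold in terms of its volume and of the length needed to contract its short based loops.
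No assumption is made on the curvature or on the diameter.
We also show that a closed manifold of unit volume has either a short closed geodesic or many short locally minimizing geodesic loops at one point.
Both results derive from a quantitative form of Goodwillie's theorem on free loop spaces.
An example shows that a lower bound on the sectional curvature cannot replace the control of short loops.
\end{abstract}

\maketitle

\section{Introduction}

Our main result is the following curvature-free estimate.

\begin{theorem} \label{theo:A}
For every $n\ge2$, there is a constant $C_n$ with the following property.
Let $M$ be a closed Riemannian $n$-manifold and let $\rho\ge C_n\vol(M)^{1/n}$.
Suppose that every loop of length at most $C_n\vol(M)^{1/n}$ can be contracted, with its base point fixed, through loops of length at most~$\rho$.
Then $M$ has a contractible closed geodesic of length at most~$C_n\,\rho$.
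\end{theorem}

Gromov~\cite{gro83} asked whether the length $\ell(M)$ of the shortest closed geodesic satisfies
\begin{equation} \label{eq:gromov}
\ell(M)\le c\,\vol(M)^{1/n}
\end{equation}
with $c$ depending only on~$n$.
By Theorem~\ref{theo:A}, this inequality holds with $c=C_n^2\lambda$ whenever the loops of length at most~$t$ contract through based loops of length at most~$\lambda t$.
Nothing is required of the spheres of dimension two or more.

The inequality~\eqref{eq:gromov} is known for essential manifolds~\cite{gro83}, for the two-sphere~\cite{cro} and for convex hypersurfaces~\cite{tre,cro}.
Sabourau~\cite{sab17} and Glynn-Adey and Liokumovich~\cite{GAL} proved its analogue for minimal hypersurfaces when the Ricci curvature is nonnegative, and \cite{sab17} asks about closed geodesics under the same assumption.
Curvature-free volume bounds exist for geodesic loops~\cite{sab04}, geodesic nets~\cite{NR04} and geodesic loops with a wide angle~\cite{rot19}.
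For closed geodesics, see~\cite{WZ,rot22,zhu,LMR} for bounds under curvature or covering assumptions.
The closest result to Theorem~\ref{theo:A} is due to Nabutovsky and Rotman~\cite{NR13}.
It gives a similar bound with the diameter in place of $\vol(M)^{1/n}$, and it only involves the loops at one point.
Their shortening process joins every point to the base point, which is why the diameter appears.

The next result has no hypothesis.
A nonconstant geodesic loop at~$x$ is \emph{locally minimizing} if no $C^0$-close loop based at~$x$ is shorter.

\begin{theorem} \label{theo:B}
Let $M$ be a closed Riemannian $n$-manifold, let $N\ge1$ be an integer, and set
\[
L=C_n\,N^{2n}\,\vol(M)^{1/n}
\]
where $C_n$ depends only on~$n$.
Then either $M$ has a contractible closed geodesic of length at most~$L$, or some point of~$M$ is the base point of $N$ distinct locally minimizing geodesic loops of length at most~$L$.
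\end{theorem}

Both theorems also hold with the filling radius in place of $\vol(M)^{1/n}$ when $M$ is oriented, see Theorem~\ref{theo:main}.
They are consequences of a homological statement.
In Section~\ref{sec:path}, we attach to~$M$ a \emph{path complex} $X_R$ for every $R>0$.
Its edges are paths of length at most~$R$, its triangles are homotopies through such paths, and every higher simplex whose triangles are present is filled in.
Thus, $X_R$ retains the fundamental group of~$M$ at scale~$R$ and forgets the higher homotopy at that scale.

\begin{theorem} \label{theo:C}
For every $k\ge1$, there is a constant $A_k$ such that, if a nonzero class of $H_k(M;\Q)$ dies in~$X_R$, then $M$ has a contractible closed geodesic of length at most~$A_kR$.
\end{theorem}

The proof rests on Goodwillie's theorem~\cite{goo} that the periodic equivariant rational homology of a free loop space depends only on the fundamental group.
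The idea of using this theorem to detect contractible periodic orbits is due to Frauenfelder and Pajitnov~\cite{FP}, who showed in this way that a Hofer--Zehnder capacity is finite for the disc cotangent bundles of rationally inessential manifolds.
To get a uniform estimate, we apply Goodwillie's theorem not to~$M$ but to one universal model for each dimension of simplex.
The lengths are then bounded by compactness.
In particular, our constants are not explicit.

The bound of~\cite{GAL} on minimal hypersurfaces remains valid when $\mathrm{Ric}\ge-1$ and $\vol(M)\le1$.
This has no analogue for closed geodesics.

\begin{proposition} \label{prop:cex}
For every $n\ge4$, there is a closed $n$-manifold which admits, for all $L,v>0$, a Riemannian metric with sectional curvature at least~$-1$, volume at most~$v$ and no closed geodesic of length at most~$L$.
\end{proposition}

We do not settle the question of~\cite{sab17}, that is, whether \eqref{eq:gromov} holds under nonnegative Ricci curvature.
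Theorem~\ref{theo:B} shows that a counter-example must have many short locally minimizing loops.
Proposition~\ref{prop:cex} shows that a proof must use the curvature assumption at scales much larger than $\vol(M)^{1/n}$.

\medskip

Manifolds are connected, closed geodesics are nonconstant, and chains have rational coefficients.

\section{Path complexes} \label{sec:path}

This section defines the complex~$X_R$ and the way the homology of~$M$ maps to it.

\medskip

A \emph{Moore path} is a $1$-Lipschitz map $p:[0,a]\to M$ with $a\ge0$.
The number~$a$ is its \emph{duration}.
Moore paths carry the topology of uniform convergence together with convergence of the durations.
With concatenation, written from left to right, they form a topological category.
Broken geodesics are always parametrized by arclength, so they are Moore paths.
The reverse of~$p$ is denoted by~$p^{-1}$.

We write $p\sim_t q$ if $p$ and~$q$ are homotopic, with fixed endpoints, through paths of length at most~$t$.

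\begin{lemma} \label{lem:paths}
\mbox{}
\begin{enumerate}
\item Two broken geodesics with $p\sim_t q$ are joined by a continuous family of Moore paths of duration at most~$t$ with the same endpoints.
\item Suppose that $x$ is the base point of fewer than~$N$ locally minimizing geodesic loops of length at most~$t$.
Then among any $N+1$ loops at~$x$ of length at most~$t$, two are related by~$\sim_{2t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take a fine partition of the parameter interval containing the break points of $p$ and~$q$.
Replace every path of the homotopy with the inscribed broken geodesic, and parametrize it by arclength.

For (2), note that a loop~$\gamma$ and a sufficiently $C^0$-close loop are homotopic through loops whose length exceeds the larger of their two lengths by arbitrarily little.
Indeed, one can shorten both loops to inscribed broken geodesics and then move the vertices.
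By the Arzel\`a--Ascoli theorem, every path component of the space of loops at~$x$ of length less than~$2t$ therefore contains a shortest loop, which is constant or locally minimizing.
So at most~$N$ components contain a loop of length at most~$t$.
\end{proof}

\begin{definition} \label{def:X}
An $m$-simplex of the \emph{path complex}~$X_R$ consists of
\begin{enumerate}
\item points $x_0,\dots,x_m$ of~$M$, not necessarily distinct;
\item for $i<j$, a broken geodesic $p_{ij}$ from $x_i$ to~$x_j$ of length at most~$R$;
\item for $i<j<k$, a continuous family $H_{ijk}$ of Moore paths from $x_i$ to~$x_k$, of duration at most~$R$, going from $p_{ij}p_{jk}$ to~$p_{ik}$.
\end{enumerate}
The faces are obtained by omitting an index.
This defines a semi-simplicial set, with chain complex $C_*(X_R)$.
For $S\subset M$, we denote by $X_R(S)$ the subcomplex formed of the simplices with vertices in~$S$.
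\end{definition}

No condition is imposed on the tetrahedra, so a simplex is determined by its faces of dimension at most two.

Fix $\delta>0$ so small that every closed ball of radius~$\delta$ is strongly convex, and that its geodesic homotheties towards the center are $1$-Lipschitz.
A triangulation~$T$ of~$M$ is \emph{fine} if its simplices have diameter at most $\min\{\delta,R/2\}$.
We assume that the vertices of every simplex are ordered, compatibly with the faces.
For a simplex~$\sigma$ of~$T$, let $B_\sigma$ be the intersection of all the closed $\delta$-balls containing~$\sigma$.
This set is convex, and $B_\tau\subset B_\sigma$ if $\tau$ is a face of~$\sigma$.

Join the vertices of~$\sigma$ by minimizing geodesics~$p_{ij}$.
Define $H_{ijk}$ by sliding the middle vertex of the broken geodesic $x_ix_jx_k$ to~$x_i$ along~$p_{ij}$.
All these paths lie in~$B_\sigma$.
We obtain a chain map
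\[
J:C_*(T)\to C_*(X_R).
\]
We say that a class of $H_k(M;\Q)$ \emph{dies in~$X_R$} if it is represented by a cycle~$z$ of some fine triangulation such that $J(z)$ is a boundary.

\section{Universal chains} \label{sec:universal}

Here we construct chains of loops in a model which does not depend on~$M$.

\subsection*{Equivariant chains}

Let $Z$ be a space with an action of $S^1=\R/\Z$, and let $C_*(Z)$ be its normalized singular chain complex.
Let $e$ be the singular simplex $t\mapsto t$ of~$S^1$, and let $Bc$ be the image of the cross product $e\times c$ under the action map.
Then $B^2=0$ and $\partial B+B\partial=0$.
If the action is trivial, then $B=0$, since $Bc$ is a sum of degenerate simplices.
Set
\[
\CP_j(Z)=\prod_{i\in\Z}C_{j-2i}(Z),\qquad
\CC_j(Z)=\bigoplus_{i\ge0}C_{j-2i}(Z),
\]
both with the differential $(dc)_i=\partial c_i+Bc_{i+1}$.
The complex $\CC_*(Z)$ computes the equivariant homology of~$Z$, see~\cite{jon,lod}.
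Forgetting the components with $i<0$ defines a chain map $\CP_*(Z)\to\CC_*(Z)$.
An element of $\CC_j(Z)$ involves only finitely many singular simplices.

An equivariant map which is an isomorphism in rational homology induces quasi-isomorphisms on $\CC_*$ and~$\CP_*$.
For $\CC_*$, filter by~$i$.
For $\CP_*$, note that it is the inverse limit of the complexes $\CC_{*+2k}$ under surjective maps.
We denote by $\widetilde{\CC}_*(Z)$ and $\widetilde{\CP}_*(Z)$ the kernels of the maps induced by $Z\to\mathrm{pt}$.

\subsection*{Cyclic nerves}

The realization $Z(\C)$ of the cyclic nerve of a topological category~$\C$ can be described as follows, see~\cite{lod,dri}.
A point is given by cyclically composable morphisms $f_0,\dots,f_k$ placed at positions $\theta_0\le\dots\le\theta_k\le\theta_0+1$.
Morphisms at the same position are composed, identities may be inserted or removed, and
\begin{equation} \label{eq:cyclic}
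(f_0,\dots,f_k;\theta_0,\dots,\theta_k)=(f_1,\dots,f_k,f_0;\theta_1,\dots,\theta_k,\theta_0+1).
\end{equation}
The circle acts by translating the positions.
If $G$ is a connected monoid, $Z(G)$ is a model for the free loop space of the simply connected space~$BG$.

\begin{theorem}[Goodwillie] \label{theo:goodwillie}
Let $G$ be a topological monoid which is a connected CW complex with the identity as a vertex.
Then $\widetilde{\CP}_*(Z(G))$ is acyclic.
\end{theorem}

Indeed, by \cite[Theorem~IV.2.1]{goo}, the augmentation $C_*(G)\to\Q$ induces an isomorphism in periodic cyclic homology.
The cyclic homology of $C_*(G)$, with its periodicity operator, is the equivariant homology of~$Z(G)$, see \cite[\S V]{goo} and~\cite{jon}.

\subsection*{The models}

Let $\C_m$ be the topological category with objects $0,\dots,m$ freely generated by
\begin{itemize}
\item a morphism $e_{ij}$ from $i$ to~$j$, for $i\ne j$;
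\item an interval $c_{ij}$ of morphisms going from $e_{ij}e_{ji}$ to the identity, for $i\ne j$;
\item an interval $h_{ijk}$ of morphisms going from $e_{ij}e_{jk}$ to~$e_{ik}$, for $i<j<k$.
\end{itemize}
Each morphism space is a CW complex whose cells are the composable words in these letters.
A word with $r$ letters of type $c$ or~$h$ is an $r$-cube, and its faces are obtained by replacing such a letter with one of its two ends.
Since the $2$-skeleton of a simplex is simply connected, all the morphism spaces are connected.

Set $Z_m=Z(\C_m)$.
This is a connected space, and $Z_0$ is a point.
The face inclusions induce equivariant maps $\delta_i:Z_{m-1}\to Z_m$.

Give weight~$1$ to the letters $e_{ij}$ and weight~$2$ to the other letters.
Passing to a face does not increase the weight of a word.
The points of~$Z_m$ whose morphisms have total weight at most~$w$ form an $S^1$-invariant subcomplex~$Z_m^w$.
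Every compact subset of~$Z_m$ lies in some~$Z_m^w$.

\begin{proposition} \label{prop:universal}
There exist integers $w_m$ and chains $\varphi_m\in\CC_m(Z_m^{w_m})$, for $m\ge0$, such that $\varphi_0$ is the point~$Z_0$ and, for $m\ge1$,
\begin{equation} \label{eq:universal}
\varphi_m\in\widetilde{\CC}_m(Z_m^{w_m}),\qquad
d\varphi_m=\sum_{i=0}^m(-1)^i(\delta_i)_*\varphi_{m-1}.
\end{equation}
\end{proposition}

\begin{proof}
Let $G$ be the monoid of endomorphisms of the object~$0$ of~$\C_m$.
All the objects are isomorphic in $\pi_0(\C_m)$, so the inclusion of~$G$ in~$\C_m$ induces a quasi-equivalence between the differential graded categories of chains.
A quasi-equivalence is an isomorphism in Hochschild homology~\cite{kel}, which is here the homology of the cyclic nerve.
Thus, $Z(G)\to Z_m$ is an isomorphism in rational homology.
By Theorem~\ref{theo:goodwillie}, the complex $\widetilde{\CP}_*(Z_m)$ is acyclic.

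We first solve \eqref{eq:universal} in~$\CP_*$.
Let $\psi_0\in\CP_0(Z_0)$ be the point, placed in the component $i=0$.
Suppose that $\psi_0,\dots,\psi_{m-1}$ have been constructed.
The chain $\sum_i(-1)^i(\delta_i)_*\psi_{m-1}$ is a cycle by the simplicial identities.
It lies in $\widetilde{\CP}_{m-1}(Z_m)$: for $m=1$ it is the difference of two points, and for $m\ge2$ this follows from the induction.
So it is the boundary of some $\psi_m\in\widetilde{\CP}_m(Z_m)$.

Let $\varphi_m$ be the image of~$\psi_m$ in $\CC_m(Z_m)$.
It involves finitely many singular simplices, so it is supported in some $Z_m^{w_m}$.
\end{proof}

\section{From fillings to closed geodesics} \label{sec:geodesic}

We now transport the universal chains to~$M$ and prove Theorem~\ref{theo:C}.

\medskip

Let $\Lambda^L$ be the space of contractible $L$-Lipschitz loops $\R/\Z\to M$, with the uniform topology.
The circle acts by $(t\cdot\gamma)(\theta)=\gamma(\theta-t)$.

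\begin{lemma} \label{lem:psi}
Every $m$-simplex $\sigma$ of~$X_R$ determines equivariant maps
\[
\Psi_\sigma:Z_m^w\to\Lambda^{wR},
\]
compatible with the inclusions as $w$ varies, such that $\Psi_\sigma\circ\delta_i$ is the map of the $i$-th face of~$\sigma$.
The loops in the image of~$\Psi_\sigma$ are contained in the union of the paths defining~$\sigma$.
\end{lemma}

\begin{proof}
Define a continuous functor from $\C_m$ to the category of Moore paths as follows.
For $i<j$, send $e_{ij}$ to~$p_{ij}$ and $e_{ji}$ to~$p_{ij}^{-1}$.
Send $c_{ij}$ to the family which retracts the backtracking path along itself, and send $h_{ijk}$ to~$H_{ijk}$.
A morphism of weight at most~$w$ is sent to a path of duration at most~$wR$.

A point of~$Z_m^w$ thus gives cyclically composable Moore paths $q_0,\dots,q_k$ at positions $\theta_0,\dots,\theta_k$.
Let $a_i$ be their durations, so that $a=\sum a_i\le wR$.
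Let $P:\R\to M$ be the $a$-periodic extension of $q_0\cdots q_k$, which is constant if $a=0$.
We associate to this point the loop
\[
\gamma(\theta)=P\Big(a\theta-\sum_{i=0}^k a_i\theta_i\Big).
\]
It is $a$-Lipschitz and depends continuously on the data.
It does not change when two paths at the same position are composed, or when an identity is removed.
Under the relabeling~\eqref{eq:cyclic}, the map~$P$ becomes $P(\cdot+a_0)$ and the sum increases by~$a_0$, so $\gamma$ does not change either.
Translating the positions by~$t$ replaces $\gamma$ with $t\cdot\gamma$.
Finally, $\gamma$ is contractible because $Z_m$ is connected and contains points which are sent to constant loops.
\end{proof}

Let $\iota:C_*(M)\to\CC_*(\Lambda^L)$ be the inclusion of the constant loops in the component $i=0$.

\begin{lemma} \label{lem:morse}
If $M$ has no contractible closed geodesic of length at most~$2L$, then $\iota$ is injective in homology.
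\end{lemma}

\begin{proof}
Let $E$ be the space of contractible $H^1$-loops with $\int_0^1|\dot\gamma|^2\le4L^2$.
The energy has no critical point in~$E$ other than the constant loops.
By the standard deformation lemmas~\cite[Chapter~1]{kli}, the inclusion $M\to E$ is a homotopy equivalence.
So $\CC_*(M)\to\CC_*(E)$ is a quasi-isomorphism.
Since $B=0$ on $C_*(M)$, the complex $C_*(M)$ is a direct summand of $\CC_*(M)$.
Hence $C_*(M)\to\CC_*(E)$ is injective in homology.

Embed $M$ isometrically in a Euclidean space.
Convolution with a sufficiently concentrated smooth kernel on~$S^1$, followed by the nearest point projection to~$M$, is a continuous equivariant map $\Lambda^L\to E$ which fixes the constant loops.
So $C_*(M)\to\CC_*(E)$ factors through~$\iota$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:C}]
Let $w=\max\{1,w_0,\dots,w_{k+1}\}$ and $L=wR$.
For every $m$-simplex $\sigma$ of~$X_R$ with $m\le k+1$, set
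\[
\Phi(\sigma)=(\Psi_\sigma)_*\varphi_m\in\CC_m(\Lambda^L).
\]
By Proposition~\ref{prop:universal} and Lemma~\ref{lem:psi}, we have $d\Phi=\Phi\partial$ in these degrees.

Let $T$ be a fine triangulation.
We claim that $\Phi J$ and~$\iota$ are chain homotopic on $C_*(T)$ in degrees at most~$k$.
For a simplex~$\sigma$ of~$T$, let $\Lambda_\sigma\subset\Lambda^L$ be the space of the loops lying in~$B_\sigma$.
The geodesic homotheties towards a vertex of~$\sigma$ preserve~$B_\sigma$ and are $1$-Lipschitz.
So $\Lambda_\sigma$ is contractible and $\widetilde{\CC}_*(\Lambda_\sigma)$ is acyclic.

The chain $(\Phi J-\iota)(\sigma)$ lies in $\widetilde{\CC}_*(\Lambda_\sigma)$.
Indeed, it vanishes if $\sigma$ is a vertex, and otherwise both of its terms are sent to zero by the map to a point.
Suppose that $D$ has been defined on the simplices of dimension less than that of~$\sigma$, with $D(\tau)\in\widetilde{\CC}_*(\Lambda_\tau)$ and
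\[
dD+D\partial=\Phi J-\iota.
\]
Then $(\Phi J-\iota-D\partial)(\sigma)$ is a cycle of $\widetilde{\CC}_*(\Lambda_\sigma)$, and we take for $D(\sigma)$ a chain of this complex which it bounds.
This proves the claim.

Now let $z$ be a $k$-cycle of~$T$, nonzero in $H_k(M;\Q)$, with $J(z)=\partial b$.
Then
\[
\iota(z)=d\big(\Phi(b)-D(z)\big).
\]
By Lemma~\ref{lem:morse}, there is a contractible closed geodesic of length at most~$2L$.
The theorem follows with $A_k=2w$.
\end{proof}

\section{Filling with few short loops} \label{sec:finite}

We show that, if there are few short loops, the local cycles of the path complex factor through a finite group and hence bound over~$\Q$.

\begin{proposition} \label{prop:finite}
Let $S\subset M$ be a set of diameter at most~$R$.
Suppose that some $x\in S$ is the base point of fewer than~$N$ locally minimizing geodesic loops of length at most~$3NR$.
Then every cycle of positive degree of $X_R(S)$ bounds in $X_{R'}(S)$, where $R'=14N^2R$.
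\end{proposition}

\begin{proof}
Call \emph{letter} a broken geodesic loop at~$x$ of length at most~$3R$.
Let $W$ be the set of products of at most~$N$ letters, including the constant loop.
By Lemma~\ref{lem:paths}, the relation $\sim_{6NR}$ has at most~$N$ classes on~$W$.

Consider a product of $m$ letters, with $N<m\le2N$.
Two of its initial segments with $0,\dots,N$ letters are related by $\sim_{6NR}$.
Replacing the longer one with the shorter one decreases the number of letters, through loops of length at most $6NR+3mR$.
Set $t_0=12NR$.
It follows that for all $\alpha,\beta\in W$, there exists $\alpha*\beta\in W$ with
\[
\alpha\beta\sim_{t_0}\alpha*\beta.
\]

Let $t_i=t_0+3NR\,i$.
The number of classes of $\sim_{t_i}$ on~$W$ is nonincreasing in~$i$ and lies between $1$ and~$N$.
So there exists $i\le N-1$ such that $\sim_{t_i}$ and $\sim_{t_{i+1}}$ agree on~$W$.
Set $t=t_i$, so that $t\le12N^2R$, and let $G$ be the quotient of~$W$ by~$\sim_t$.

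The operation~$*$ makes $G$ a finite group.
Indeed, if $\alpha\sim_t\alpha'$ and $\beta\sim_t\beta'$, then $\alpha\beta\sim_{t_{i+1}}\alpha'\beta'$, so $*$ is well defined on~$G$.
Both $(\alpha*\beta)*\gamma$ and $\alpha*(\beta*\gamma)$ are related to $\alpha\beta\gamma$ by $\sim_{t_1}$, which gives associativity.
The inverse is given by the reverse loop.

For $y\in S$, fix a minimizing geodesic~$q_y$ from $x$ to~$y$.
An edge~$p$ of $X_R(S)$ from $y$ to~$y'$ gives a letter $\bar p=q_y\,p\,q_{y'}^{-1}$, and hence an element~$[p]$ of~$G$.
In a triangle, we have $\bar p_{01}\bar p_{12}\sim_{6R}\bar p_{02}$, so $[p_{01}][p_{12}]=[p_{02}]$.
This defines a semi-simplicial map~$u$ from $X_R(S)$ to the nerve of~$G$.

Conversely, choose a representative $\lambda_g\in W$ of every $g\in G$.
For every pair $g,h$, choose by Lemma~\ref{lem:paths} a family of Moore paths of duration at most~$t$ from $\lambda_g\lambda_h$ to~$\lambda_{gh}$.
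This defines a semi-simplicial map~$v$ from the nerve of~$G$ to $X_{R'}(S)$.

Let us show that $v\circ u$ is chain homotopic to the inclusion.
Given a simplex of $X_R(S)$, consider the standard triangulation of the prism over it, with simplices $(0,\dots,i,i',\dots,m')$.
Send the bottom by the inclusion and the top by $v\circ u$.
For $i\le j$, send the edge $(i,j')$ to $p_{ij}\,q_{x_j}^{-1}$, where $p_{ii}$ is constant.
There remain two types of triangles.
For $(i,j,k')$ with $i<j\le k$, we have
\[
p_{ij}\cdot p_{jk}\,q_{x_k}^{-1}\sim_{3R}p_{ik}\,q_{x_k}^{-1}.
\]
For $(i,j',k')$ with $i\le j<k$, we have
\[
p_{ij}\,q_{x_j}^{-1}\cdot\lambda_{[p_{jk}]}\sim_{t+2R}p_{ij}\,q_{x_j}^{-1}\,\bar p_{jk}\sim_{5R}p_{ik}\,q_{x_k}^{-1}.
\]
Since $t+2R\le R'$, we can fill these triangles in $X_{R'}(S)$, making one choice for each triangle over each edge or triangle of $X_R(S)$.
The higher simplices of the prisms are then determined, and they provide the chain homotopy.

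The rational homology of a finite group vanishes in positive degrees, which concludes the proof.
\end{proof}

\section{Main theorem}

Recall that the filling radius of a closed oriented Riemannian $n$-manifold~$M$ is the infimum of the numbers~$r$ such that the fundamental class vanishes in the $r$-neighborhood of the Kuratowski embedding $M\subset L^\infty(M)$.
By~\cite{gro83},
\begin{equation} \label{eq:fillrad}
\FillRad(M)\le c_n\vol(M)^{1/n}
\end{equation}
where $c_n$ depends only on~$n$.

\begin{theorem} \label{theo:main}
Let $M$ be a closed oriented Riemannian $n$-manifold and let $d>2\FillRad(M)$.
\begin{enumerate}
\item Let $\rho\ge3d$.
If every loop of length at most~$3d$ contracts, with its base point fixed, through loops of length at most~$\rho$, then $M$ has a contractible closed geodesic of length at most $2A_n\rho$.
\item Let $R=(14N^2)^nd$.
If every point is the base point of fewer than~$N$ locally minimizing geodesic loops of length at most~$R$, then $M$ has a contractible closed geodesic of length at most $A_nR$.
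\end{enumerate}
\end{theorem}

\begin{proof}
Let $V$ be the semi-simplicial set of the tuples of points of~$M$ of diameter at most~$d$.
Fix $r$ with $\FillRad(M)<r<d/2$.
The fundamental cycle of a triangulation of~$M$ bounds a singular chain in the $r$-neighborhood of~$M$ in $L^\infty(M)$.
Subdivide barycentrically until the simplices of this chain have diameter at most $d-2r$ and the triangulation~$T$ of~$M$ is fine at scale~$d$.
Send every vertex to a point of~$M$ at distance at most~$r$ from it, the points of~$M$ being fixed.
This shows that the fundamental cycle~$z$ of~$T$, viewed as a chain of tuples, bounds in~$V$.

By Theorem~\ref{theo:C}, it is now enough to extend~$J$ to a chain map $\theta:C_*(V)\to C_*(X_R)$ in degrees at most $n+1$, with $R=2\rho$ in the first case.
In both cases, we send every ordered pair $(x,y)$ to a minimizing geodesic~$p_{xy}$.

In the first case, the loop $p_{xy}p_{yz}p_{xz}^{-1}$ of a triple has length at most~$3d$.
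Therefore,
\[
p_{xy}p_{yz}\sim_{4d}\big(p_{xy}p_{yz}p_{xz}^{-1}\big)p_{xz}\sim_{\rho+d}p_{xz}.
\]
By Lemma~\ref{lem:paths}, we can assign a triangle of $X_{2\rho}$ to every triple, using~$J$ for the triangles of~$T$.
This determines a semi-simplicial map $V\to X_{2\rho}$.

In the second case, set $R_m=(14N^2)^{m-1}d$.
We define~$\theta$ by induction so that, for an $m$-simplex $\sigma$ of~$V$ with vertex set~$S$, the chain $\theta(\sigma)$ lies in $X_{R_m}(S)$.
If $\sigma$ is a simplex of~$T$, we set $\theta(\sigma)=J(\sigma)$.
Otherwise, for $2\le m\le n+1$, the chain $\theta(\partial\sigma)$ is a cycle of positive degree of $X_{R_{m-1}}(S)$.
Since $3NR_{m-1}\le R$, Proposition~\ref{prop:finite} provides a filling $\theta(\sigma)$ in $X_{R_m}(S)$.
As $R_{n+1}=R$, we are done.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{theo:A} and~\ref{theo:B}]
If $M$ is orientable, apply Theorem~\ref{theo:main} with $d=3c_n\vol(M)^{1/n}$, which is possible by~\eqref{eq:fillrad}.
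Otherwise, apply it to the orientation cover, which has twice the volume of~$M$.
Based contractions lift to this cover.
Its contractible closed geodesics project to contractible closed geodesics, and its distinct locally minimizing loops at a point project to distinct locally minimizing loops.
\end{proof}

\begin{remark}
The recent preprint~\cite{OAI} shows that a closed $n$-manifold with $n\ge4$ and scalar curvature at least~$1$ has filling radius bounded in terms of~$n$.
Granting this result, Theorems~\ref{theo:A} and~\ref{theo:B} hold for such manifolds with $\vol(M)^{1/n}$ replaced by~$1$.
\end{remark}

\section{A counter-example with a lower curvature bound}

In this last section, we prove Proposition~\ref{prop:cex}.
We start from a noncompact quotient of the four-dimensional geometry~$F^4$, see~\cite{wal}.
This is a torus bundle over a hyperbolic surface, in which every loop of a fiber can be shortened by moving it towards a cusp.
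We collapse the fibers and close the cusps.

It is enough to construct metrics $g_\varepsilon$ on a closed $4$-manifold~$M$, and positive constants $K$ and~$c$ independent of~$\varepsilon$, such that
\[
\sec(g_\varepsilon)\ge-K,\qquad \ell(M,g_\varepsilon)\ge c,\qquad \lim_{\varepsilon\to0}\vol(M,g_\varepsilon)=0.
\]
The proposition then follows by rescaling and, for $n>4$, by taking the product with a large flat torus.

\subsection*{The metrics}

Let $\tau=x+ie^s$ be the coordinate on the hyperbolic plane~$\HH^2$, and let $(a,b)$ be the coordinates on~$\R^2$.
Consider the metrics
\begin{equation} \label{eq:metric}
ds^2+f(s)^2dx^2+p(s)^2(da-x\,db)^2+q(s)^2db^2 .
\end{equation}
For
\begin{equation} \label{eq:homog}
f=e^{-s},\qquad p=\varepsilon e^{-s/2},\qquad q=\varepsilon e^{s/2},
\end{equation}
this is the sum of the hyperbolic metric and of $\varepsilon^2|da-\tau\,db|^2/\operatorname{Im}\tau$.
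It is invariant under $\R^2\rtimes\SL_2(\R)$, and its isometry type does not depend on~$\varepsilon$.

Let $\Gamma\subset\SL_2(\Z)$ be the principal congruence subgroup of level~$3$, which acts freely on~$\HH^2$.
The quotient of $\HH^2\times\R^2$ by $\Z^2\rtimes\Gamma$ is a torus bundle over the finite-area surface $\Sigma=\HH^2/\Gamma$.
Each of its finitely many ends is isometric to the quotient of $\{s>0\}$ by $\Z^2$ and by
\[
(x,a,b)\mapsto(x+3,a+3b,b).
\]
The level sets of~$s$ in an end are circle bundles, with connection form $da-x\,db$, over the torus $\R/3\Z\times\R/\Z$ with coordinates $(x,b)$.

Let $\varepsilon$ be small and set $S=2\log(1/\varepsilon)$.
In every end, we modify the functions~\eqref{eq:homog} for $s\ge1$ as follows.
\begin{itemize}
\item The function~$f$ is positive, independent of~$\varepsilon$, equal to $e^{-s}$ for $s\le1$ and constant for $s\ge2$.
\item We set $q(s)=Q(s-S)$, where $Q$ is a fixed nondecreasing function, equal to $e^{t/2}$ for $t\le0$ and constant for $t\ge1$.
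Thus, $q$ is unchanged for $s\le S$.
\item The function~$p$ is obtained by rounding the corner of
\[
\min\{\varepsilon e^{-s/2},\ 2\pi(S+2-s)\}.
\]
It is unchanged for $s\le S+1$, it is linear near $S+2$, and it satisfies $-2\pi\le p'<0$ and $p''\le p$.
\end{itemize}
At $s=S+2$, the circles close up smoothly, and the end becomes a disc bundle over the torus.
We obtain a closed manifold~$M$ with a smooth metric~$g_\varepsilon$.
Note that $p\le q$ in the ends.
Since $pq=O(\varepsilon^2)$, the volume is $O(\varepsilon^2\log(1/\varepsilon))$.

To estimate the curvature, use the orthonormal frame
\[
e_1=\partial_s,\qquad e_2=\frac{\partial_x}{f},\qquad e_3=\frac{\partial_b+x\,\partial_a}{q},\qquad e_4=\frac{\partial_a}{p}.
\]
Up to sign, its structure functions are $f'/f$, $q'/q$, $p'/p$ and $p/(fq)$.
For $0\le s\le S+1$, they are bounded independently of~$\varepsilon$, together with their derivatives, so the curvature is bounded.
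For $s\ge S+1$, the number $\kappa=1/(fq)$ is a constant independent of~$\varepsilon$.
By the structure equations, the sectional curvature of $e_1\wedge e_4$ is $-p''/p\ge-1$, and the other components of the curvature tensor are constant multiples of $\kappa p'$ or $\kappa^2p^2$.
Hence $\sec(g_\varepsilon)\ge-K$.

\subsection*{Absence of short closed geodesics}

Along a unit speed geodesic of~\eqref{eq:metric}, set
\[
\mu=p^2(\dot a-x\dot b),\qquad \nu=q^2\dot b.
\]
The Killing fields $\partial_a$, $\partial_b$ and $\partial_x+b\,\partial_a$ give the conservation laws
\begin{equation} \label{eq:conserved}
\dot\mu=0,\qquad \dot\nu=\mu\dot x,\qquad \frac{d}{dt}(f^2\dot x)=-\frac{\mu\nu}{q^2}.
\end{equation}
These fields extend smoothly across the zero section $\{p=0\}$, so the laws also hold there.
Where $p>0$, we have in addition
\begin{equation} \label{eq:radial}
\ddot s=ff'\dot x^2+\frac{\mu^2p'}{p^3}+\frac{\nu^2q'}{q^3}.
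\end{equation}

Let $c>0$ be smaller than $1/4$, than $\min f$, and than the length of every noncontractible loop of $\Sigma\setminus\{s>1\}$.
Suppose that $\gamma$ is a closed geodesic of length $l\le c$.

Assume first that $\gamma$ avoids the regions $\{s>1\}$.
Its projection to~$\Sigma$ is contractible.
So $\gamma$ lifts to a geodesic of the homogeneous metric on $\HH^2\times\R^2$ along which $\tau$ is periodic.
The group $\SL_2(\R)$ acts transitively on the nonzero covectors of~$\R^2$, so after applying an isometry we may assume that $\mu=0$.
By~\eqref{eq:conserved}, $f^2\dot x$ is constant, and it vanishes since $x$ is periodic.
Then~\eqref{eq:radial} reads $\ddot s=\nu^2/(2q^2)$.
As $s$ is periodic, we get $\nu=0$ and $\dot s=0$.
Thus $\gamma$ is constant, a contradiction.

Otherwise, $\gamma$ lies in the region $\{s>1/2\}$ of a closed-up end.
Since $l<\min f$, the coordinate~$x$ lifts to a real periodic function along~$\gamma$.
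The function~$\nu$ is periodic as well.

Suppose that $\mu\ne0$.
By~\eqref{eq:conserved},
\[
\frac{d}{dt}(f^2\dot\nu)=-\frac{\mu^2}{q^2}\,\nu .
\]
Integrating over a period, we see that $\nu$ vanishes somewhere.
Multiplying by~$\nu$ and using $|\mu|\le p\le q$, we obtain
\[
(\min f)^2\int\dot\nu^2\le\int\nu^2\le l^2\int\dot\nu^2 .
\]
Hence $\nu=0$ and $\dot x=0$.
Since $p\ge|\mu|>0$ along~$\gamma$, the equation~\eqref{eq:radial} applies and gives $\ddot s<0$, which is impossible.

Suppose that $\mu=0$.
As before, $\dot x=0$ and $\nu$ is constant.
If $\nu\ne0$, the coordinate~$b$ winds around $\R/\Z$, so $q\le l<1/4$ at some point of~$\gamma$.
Then $\gamma$ lies in $\{s<S\}$, where $q'>0$, and \eqref{eq:radial} gives $\ddot s>0$, which is impossible.
If $\nu=0$, then $\gamma$ runs along a diameter of a fiber of the disc bundle, and it cannot close up in $\{s>1/2\}$.

Therefore $\ell(M,g_\varepsilon)\ge c$, and Proposition~\ref{prop:cex} is proved. \qed

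\end{document}
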